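\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\gen}{\mathfrak{ng}}

\begin{document}

\title{Linear estimate of fundamental groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M^n$ be a complete Riemannian manifold with nonnegative Ricci curvature. We prove that every finitely generated subgroup of $\pi_1(M^n)$ has a generating set with at most $6n+1$ elements. The previous explicit bound, due to Xu, was $n^{n^{20n}}$. If $M^n$ is compact, $\pi_1(M^n)$ needs at most $3.69n+2$ generators. The linear order is optimal, but the bound $n$ suggested by the torus is false: we construct compact $n$-manifolds with positive Ricci curvature whose fundamental groups need at least $(2-o(1))n$ generators. The tools are a doubling inequality for the Hilbert series of a covering $p$-group, and a surgery which removes fixed points of high codimension and keeps the Ricci curvature positive.
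\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

For a group $\Gamma$, let $\gen(\Gamma)$ be the least cardinality of a generating set. The flat torus $T^n$ has $\gen\big(\pi_1(T^n)\big)=n$, and by Bochner's theorem no compact $n$-manifold with $Rc\geq 0$ has a larger real first Betti number. However, the real Betti number does not see torsion, and it says nothing about finite fundamental groups. This leads to the following question.

\begin{question}\label{ques main}
Let $(M^n,g)$ be complete with $Rc\geq 0$. How many generators can a finitely generated subgroup of $\pi_1(M^n)$ need? Are $n$ generators always enough?
\end{question}

For compact flat manifolds, Dekimpe and Penninckx conjectured that $n$ generators are enough, and $2n$ are known to suffice (see \cite{Chung}). For nonnegative sectional curvature, Gromov \cite{Gromov-flat} obtained in $1978$ a bound which is exponential in $n$, by applying Toponogov's theorem to a short basis.

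For $Rc\geq 0$, Milnor \cite{Milnor} showed in $1968$ that finitely generated subgroups of $\pi_1(M^n)$ have polynomial growth. By Gromov's theorem \cite{Gromov-poly} they are virtually nilpotent. Milnor also conjectured that $\pi_1(M^n)$ itself is finitely generated. This was disproved by Bru\`e, Naber and Semola \cite{BNS7}, \cite{BNS6} for $n\geq 6$, and in $2026$ by Wu and Yan \cite{WY} for $n=4,5$. So the restriction to finitely generated subgroups in Question \ref{ques main} is necessary.

In $2011$, Kapovitch and Wilking \cite{KW} proved that these subgroups satisfy $\gen(\Gamma)\leq C(n)$. They argued by contradiction, using Ricci limit spaces, and their constant is not explicit. In $2019$, Xu \cite{Xu} made the argument effective through a quantitative form of Cheeger--Colding's almost splitting theory.

\begin{theorem}[Xu]\label{thm Xu}
If $(M^n,g)$ is complete with $Rc\geq 0$ and $\Gamma\subseteq\pi_1(M^n)$ is finitely generated, then $\gen(\Gamma)\leq n^{n^{20n}}$.
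\end{theorem}

We know of no better explicit bound in the literature. In this paper we determine the correct order of growth in Question \ref{ques main}. Write $b_1(M;\Fp)=\dim H_1(M;\Fp)$ and
\[
c_0=\frac{\log 2}{\log\frac{1+\sqrt2}{2}}<3.69 .
\]

\begin{theorem}\label{thm upper}
Let $(M^n,g)$ be a complete Riemannian manifold with $Rc\geq 0$, and let $p$ be a prime.
\begin{enumerate}
\item We have $b_1(M;\Fp)\leq 6n-1$, and every finitely generated subgroup $\Gamma$ of $\pi_1(M)$ satisfies
\[
\gen(\Gamma)\leq 6n+1 .
\]
\item If $M$ is compact, then $b_1(M;\Fp)\leq c_0n$ and $\gen\big(\pi_1(M)\big)\leq c_0n+2$.
\item If $M$ is compact and $p\geq 2(n+1)\log(4n+4)$, then $b_1(M;\Fp)\leq n$.
\end{enumerate}
\end{theorem}

With a non-explicit threshold for $p$, statement (3) follows from the generalized Margulis lemma of \cite{KW}. Combining (2) with the soul theorem \cite{CG}, we also replace Gromov's exponential bound by a linear one.

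\begin{cor}
If $(M^n,g)$ is complete with $sec\geq 0$, then $\gen\big(\pi_1(M)\big)\leq c_0n+2$.
\end{cor}

Our second theorem gives a negative answer to the second part of Question \ref{ques main}, even for compact manifolds with positive Ricci curvature.

\begin{theorem}\label{thm lower}
For every $n\geq 10^5$ there is a compact Riemannian manifold $(M^n,g)$ with $Rc>0$ and
\[
\gen\big(\pi_1(M)\big)\geq b_1(M;\mathbb{F}_2)\geq 2n-4n^{\frac23}\log n>n .
\]
\end{theorem}

\begin{remark}
We do not determine the best coefficient of $n$. Asymptotically it lies between $2$ and $6$, and between $2$ and $c_0$ for fundamental groups of compact manifolds. In particular, we do not know whether $2n$ generators always suffice. Theorem \ref{thm lower} says nothing about the flat case or the case $sec\geq 0$.

The only comparison result used for Theorem \ref{thm upper} is that of Bishop--Gromov. No splitting theorem and no limit space appears. To pass from Betti numbers to generators we quote results from group theory, one of which (Theorem \ref{thm GL}) depends on the classification of finite simple groups.
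\end{remark}

The proofs have three ingredients. The \textbf{first} one links minimizing geodesics with the group algebra. Let a finite $p$-group $G$ act freely and isometrically on $N^n$, and let $I\subset\Fp[G]$ be the augmentation ideal. To each pair $x,y\in N$ we attach an integer, its degree. It records how deep in the filtration $\{I^j\}$ one can go using those $\gamma\in G$ which move $y$ closer to $x$. The degree is superadditive along minimizing geodesics, and its distribution on a generic orbit is given exactly by the Hilbert series $H_G$ of the filtration. Cutting geodesics in half then gives $H_G(t)\leq 2^nH_G(t^2)$ when $N$ is compact with $Rc\geq 0$.

The use of powers of $I$ to control products of group elements comes from Olson's work on zero-sum sequences \cite{Olson}. Splitting a degree and counting the elements of low degree is modeled on the polynomial method of \cite{CLP} and \cite{EG}. Estimating each half of a geodesic from one endpoint is as in the segment inequality of Cheeger and Colding \cite{CC}.

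The \textbf{second} ingredient turns an action with fixed points into a free action, at the cost of relatively few dimensions. We remove a neighborhood of the fixed points, make the new boundary convex by a conformal change, and close it up with a small warped sphere. Surgery with a small sphere factor under $Rc>0$ goes back to Sha and Yang \cite{SY}. Related constructions are in Hupp--Naber--Wang \cite{HNW} and Reiser--Tripaldi \cite{RT}. In our setting the fixed point sets of different elements intersect each other. We handle this by reducing the curvature condition to a linear differential inequality, whose solutions can be added.

The \textbf{third} ingredient is that $(\mathbb{Z}/2)^2$ acts effectively on a circle, which gives two generators for one dimension. We build a manifold of dimension $j+3$ with $Rc>0$ and an action of $(\mathbb{Z}/2)^{2j}$. An error-correcting code provides a large subgroup whose fixed points have high codimension, and the second ingredient applies to it.

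Parts I and II contain the first two ingredients and are independent of each other. Part III proves Theorems \ref{thm upper} and \ref{thm lower}. Manifolds are connected, and have no boundary unless we say so. We write $V(\cdot)$ for volume, and regard symmetric $2$-tensors as quadratic forms.

\section*{Part I. Minimizing geodesics control the Hilbert series}

In this part, $G$ is a finite $p$-group acting freely and isometrically on a complete Riemannian manifold $N^n$. The augmentation ideal $I\subset\Fp[G]$ is spanned by the elements $\gamma-e$, $\gamma\in G$. It is a nilpotent two-sided ideal. With $I^0=\Fp[G]$, the \textbf{Hilbert series} of $G$ is the polynomial
\[
H_G(t)=\sum_{j\geq 0}\dim\big(I^j/I^{j+1}\big)\,t^j .
\]
We will prove the following theorem.

\begin{theorem}\label{thm Hilbert}
Assume that $N^n$ has $Rc\geq 0$, and let $0<t<1$. Then
\begin{equation}\label{eq complete}
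H_G(t)\leq \Big(\frac{21}{2}\Big)^nH_G(t^5).
\end{equation}
If $N$ is compact, then
\begin{equation}\label{eq compact}
H_G(t)\leq 2^nH_G(t^2).
\end{equation}
\end{theorem}

\section{The degree of a pair of points}

No curvature assumption is needed in this section.

\begin{definition}
For $x,y\in N$, set
\[
\mathcal{A}(x,y)=\big\{\gamma\in G:\ d(x,\gamma y)<d(x,y)\big\}.
\]
The \textbf{degree} $\deg(x,y)$ is the largest $j\geq 0$ such that $I^j$ contains an element of the form
\begin{equation}\label{eq form}
e+\sum_{\gamma\in\mathcal{A}(x,y)}c_\gamma\gamma,\qquad c_\gamma\in\Fp .
\end{equation}
\end{definition}

Since $e\notin\mathcal{A}(x,y)$, an element of the form (\ref{eq form}) is not zero. As $I$ is nilpotent, the degree is finite. It depends only on the set $\mathcal{A}(x,y)$, so it is a Borel function on $N\times N$.

\begin{lemma}\label{lem superadd}
If $d(x,z)+d(z,y)=d(x,y)$, then
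\[
\deg(x,y)\geq\deg(x,z)+\deg(z,y).
\]
\end{lemma}

\begin{proof}
Let $\gamma\in\mathcal{A}(x,z)\cup\{e\}$ and $\eta\in\mathcal{A}(z,y)\cup\{e\}$, not both equal to $e$. Then
\[
d(x,\gamma\eta y)\leq d(x,\gamma z)+d(z,\eta y)<d(x,z)+d(z,y)=d(x,y),
\]
so $\gamma\eta\in\mathcal{A}(x,y)$. Hence if $w_1\in I^{j_1}$ has the form (\ref{eq form}) for $(x,z)$, and $w_2\in I^{j_2}$ has this form for $(z,y)$, then $w_1w_2\in I^{j_1+j_2}$ has this form for $(x,y)$.
\end{proof}

\begin{lemma}\label{lem count}
For every $x\in N$ and almost every $y\in N$,
\[
\sum_{\gamma\in G}t^{\deg(x,\gamma y)}=H_G(t).
\]
\end{lemma}

\begin{proof}
First, for $x_1\neq x_2$ the set $\{y: d(x_1,y)=d(x_2,y)\}$ has measure zero. Indeed, both distance functions are smooth away from $x_1,x_2$ and their cut loci. If they had the same value and the same gradient at such a point, following the geodesic backward would give $x_1=x_2$. So the set is contained in the union of a null set and a smooth hypersurface.

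The action is free, so for almost every $y$ the numbers $d(x,\gamma y)=d(\gamma^{-1}x,y)$ are pairwise distinct. Fix such a $y$, and list $G$ as $\gamma_1,\gamma_2,\dots$ in increasing order of $d(x,\gamma y)$. Then
\[
\mathcal{A}(x,\gamma_iy)\,\gamma_i=\{\gamma_1,\dots,\gamma_{i-1}\}.
\]
Right multiplication by $\gamma_i$ maps $I^j$ onto itself. Therefore $\deg(x,\gamma_iy)\geq j$ if and only if $I^j$ contains an element $\gamma_i+\sum_{l<i}c_l\gamma_l$. By Gaussian elimination, exactly $\dim I^j$ indices $i$ have this property. So exactly $\dim(I^j/I^{j+1})$ indices satisfy $\deg(x,\gamma_iy)=j$.
\end{proof}

Averaging over the substitutions $y\mapsto\gamma y$, we get the following.

\begin{cor}\label{cor integral}
If $U,U'\subseteq N$ are $G$-invariant Borel sets of finite volume, then
\[
\int_{U\times U'}t^{\deg(x,y)}\,dx\,dy=\frac{H_G(t)}{|G|}\,V(U)\,V(U').
\]
\end{cor}

\section{Subsegments and the doubling inequality}

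Let $\mathcal{R}\subseteq N\times N$ be the set of pairs $(x,y)$ such that $y$ is not in the cut locus of $x$. It is open, symmetric and of full measure. For $(x,y)\in\mathcal{R}$, let $\sigma_{x,y}:[0,1]\to N$ be the minimizing geodesic from $x$ to $y$. For $0\leq a<b\leq 1$, define
\[
\Phi_{a,b}:\mathcal{R}\to\mathcal{R},\qquad \Phi_{a,b}(x,y)=\big(\sigma_{x,y}(a),\sigma_{x,y}(b)\big).
\]

\begin{lemma}\label{lem subsegment}
If $Rc\geq 0$, then every Borel function $F\geq 0$ on $N\times N$ satisfies
\[
\int_{\mathcal{R}}F\circ\Phi_{a,b}\leq (b-a)^{-n}\int_{\mathcal{R}}F .
\]
\end{lemma}

\begin{proof}
Fix $x$. Let $\Sigma\subseteq T_xN$ be the open star-shaped domain inside the tangent cut locus, and let $J$ be the Jacobian of $\exp_x$. The Bishop--Gromov comparison gives $J(v)\leq J(bv)$ for $v\in\Sigma$. Hence
\begin{align*}
\int_\Sigma F(x,\exp_x bv)J(v)\,dv&\leq\int_\Sigma F(x,\exp_x bv)J(bv)\,dv\\
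&\leq b^{-n}\int_NF(x,z)\,dz .
\end{align*}
Integrating in $x$ proves the case $a=0$. Exchanging the two endpoints proves the case $b=1$. In general $\Phi_{a,b}=\Phi_{a/b,1}\circ\Phi_{0,b}$, and $b^{-n}(1-a/b)^{-n}=(b-a)^{-n}$.
\end{proof}

\begin{prop}\label{prop Holder}
Assume $Rc\geq 0$, and let $L\geq 2$ be an integer. Let $U,U_1,\dots,U_{L-1}$ be $G$-invariant Borel sets of finite positive volume. Suppose that $\sigma_{x,y}(i/L)\in U_i$ for all $(x,y)\in\mathcal{R}\cap(U\times U)$ and $1\leq i\leq L-1$. Then for $0<t<1$,
\[
H_G(t)\leq L^nH_G(t^L)\prod_{i=1}^{L-1}\Big(\frac{V(U_i)}{V(U)}\Big)^{\frac2L}.
\]
\end{prop}

\begin{proof}
Put $U_0=U_L=U$ and $z_i=\sigma_{x,y}(i/L)$. Since $t<1$, Lemma \ref{lem superadd} gives
\[
t^{\deg(x,y)}\leq\prod_{i=1}^Lt^{\deg(z_{i-1},z_i)} .
\]
We apply H\"older's inequality, and then Lemma \ref{lem subsegment} to the function which equals $t^{L\deg}$ on $U_{i-1}\times U_i$ and vanishes elsewhere:
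\begin{align*}
\int_{U\times U}t^{\deg}&\leq\prod_{i=1}^L\Big(\int_{U\times U}t^{L\deg(z_{i-1},z_i)}\,dx\,dy\Big)^{\frac1L}\\
&\leq L^n\prod_{i=1}^L\Big(\int_{U_{i-1}\times U_i}t^{L\deg}\Big)^{\frac1L}.
\end{align*}
Now evaluate both sides by Corollary \ref{cor integral}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm Hilbert}]
If $N$ is compact, take $L=2$ and $U=U_1=N$ in Proposition \ref{prop Holder}. This gives (\ref{eq compact}).

In general, fix $o\in N$, let $D$ be the diameter of the orbit $Go$, and put $W_R=\{x: d(x,Go)<R\}$. This is the preimage of a ball of radius $R$ in $N/G$. Volume comparison on $N/G$ gives $V(W_{cR})\leq c^nV(W_R)$ for $c\geq 1$.

For $x,y\in W_R$ we have $d(x,y)<2R+D$. Hence $\sigma_{x,y}(i/L)\in W_{c_iR}$, where
\[
c_i=1+\Big(2+\frac DR\Big)\min\Big\{\frac iL,\ 1-\frac iL\Big\}.
\]
Apply Proposition \ref{prop Holder} with $L=5$, $U=W_R$ and $U_i=W_{c_iR}$, and let $R\to\infty$. The numbers $c_1,\dots,c_4$ tend to $\frac75,\frac95,\frac95,\frac75$, so
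\[
H_G(t)\leq\Big[5\Big(\frac{63}{25}\Big)^{\frac45}\Big]^nH_G(t^5).
\]
Since $(63/25)^4<(21/10)^5$, we obtain (\ref{eq complete}).
\end{proof}

\begin{remark}
The constant $2^n$ in (\ref{eq compact}) is sharp. The group $G=(\mathbb{Z}/p^r)^n$ acts freely on a flat torus $T^n$, and $H_G(t)/H_G(t^2)=(1+t)^n/(1+t^{p^r})^n$. Let $r\to\infty$ and then $t\to 1$.
\end{remark}

\section*{Part II. Removing fixed points of high codimension}

In this part we prove the following theorem.

\begin{theorem}\label{thm remove}
Let a finite group $G$ act isometrically on a compact Riemannian manifold $(X^m,g)$ with $Rc>0$. Let $q,f\geq 2$ be integers with
\begin{equation}\label{eq qf}
q^2\geq m+2q+\frac{(m+q)^2}{f}.
\end{equation}
Assume that for each $\gamma\neq e$, every component of the fixed point set of $\gamma$ has codimension at least $q+3$. Then $G$ acts freely and isometrically on a compact manifold $N^{m+f}$ with $Rc>0$.
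\end{theorem}

For large $m$, condition (\ref{eq qf}) allows both $q$ and $f$ to be of order $m^{2/3}$.

\section{Closing up a convex weighted domain}

For a metric $h$ and a smooth function $w>0$, set
\[
Rc_{h,w}=Rc_h-f\,\frac{\nabla^2_hw}{w}.
\]
This is a Bakry--\'Emery tensor. It is the horizontal part of the Ricci tensor of the warped product $h+w^2g_{\mathbb{S}^f}$ (see \cite{Lott}). The mixed part of that Ricci tensor vanishes, and on a vertical unit vector its value is
\begin{equation}\label{eq vertical}
(f-1)\frac{1-|\nabla w|^2}{w^2}-\frac{\Delta w}{w}.
\end{equation}
We call a boundary strictly convex if $\langle\nabla_Y\nu,Y\rangle>0$ for all tangent vectors $Y\neq 0$, where $\nu$ is the outward unit normal.

\begin{prop}\label{prop close}
Let $(\Omega^m,h)$ be a compact manifold with nonempty strictly convex boundary. Let $f\geq 2$, and let $w>0$ be a smooth function on $\Omega$ with $Rc_{h,w}>0$. If $G$ acts freely on $\Omega$ and preserves $h$ and $w$, then $G$ acts freely and isometrically on a compact manifold $N^{m+f}$ with $Rc>0$.
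\end{prop}

\begin{proof}
\textbf{Step (1)}. We construct a $G$-invariant smooth function $\beta\geq 0$ which vanishes exactly on $\partial\Omega$, has $d\beta\neq 0$ there, and is such that
\[
B=-\nabla^2\beta-2\,d\log w\cdot d\beta
\]
satisfies $B\geq 0$ on $\Omega$ and $B>0$ near $\partial\Omega$.

Let $\tau$ be the distance to $\partial\Omega$. On a small collar $\{\tau\leq\tau_0\}$, the function $\tau$ is smooth and $-\nabla^2\tau$ is positive definite on $\ker d\tau$. So for large $K$,
\[
K\,d\tau^2-\nabla^2\tau-2\,d\log w\cdot d\tau>0
\]
on this collar. Define $\zeta$ by $\zeta(0)=0$,
\[
\zeta'(\tau)=\exp\Big(-K\tau-\frac{1}{\tau_0-\tau}\Big)\quad\text{for }\tau<\tau_0,
\]
and $\zeta'=0$ for $\tau\geq\tau_0$. Then $-\zeta''\geq K\zeta'$, and $\beta=\zeta(\tau)$ has the required properties.

\textbf{Step (2)}. Give $\Omega\times\mathbb{R}^{f+1}$ the metric $h+w^2|dy|^2$. It is invariant under translations in $y$, so its curvature is bounded. For $\lambda>0$, put
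\[
F(x,y)=|y|^2-\lambda^2\beta(x),\qquad N_\lambda=F^{-1}(0).
\]
Then $N_\lambda$ is a smooth compact hypersurface without boundary. It is connected, because its dense open subset over the interior of $\Omega$ is an $\mathbb{S}^f$-bundle. The group $G$ acts on it freely and isometrically through the first factor. We show that $N_\lambda$ has $Rc>0$ for small $\lambda$. Below, $c$ and $C$ are positive constants independent of $\lambda$.

In the warped metric, the Hessians of $|y|^2$ and $\beta$ are
\[
2|dy|^2-2\,d\log w\cdot d(|y|^2)\qquad\text{and}\qquad\nabla_h^2\beta+w\langle\nabla w,\nabla\beta\rangle|dy|^2 .
\]
On $TN_\lambda$ we have $d(|y|^2)=\lambda^2d\beta$. Hence along $N_\lambda$,
\begin{align*}
\nabla^2F\big|_{TN_\lambda}&=\big(2-\lambda^2w\langle\nabla w,\nabla\beta\rangle\big)|dy|^2+\lambda^2B,\\
|\nabla F|^2&=\lambda^2\big(4w^{-2}\beta+\lambda^2|\nabla\beta|^2\big).
\end{align*}
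The second fundamental form of $N_\lambda$ is $\nabla^2F/|\nabla F|$.

Consider points over a fixed neighborhood of $\partial\Omega$ on which $B\geq c\,h$. For small $\lambda$, all principal curvatures $\kappa_i$ are at least $c\lambda^2/|\nabla F|$. Moreover, $TN_\lambda$ contains $\{0\}\times y^\perp$, which has dimension at least $f\geq 2$. So at least two of the $\kappa_i$ are at least $c/|\nabla F|$. By the Gauss equation,
\[
Rc_{N_\lambda}\geq\min_i\Big(\kappa_i\sum_{l\neq i}\kappa_l\Big)-C\geq\frac{c}{\beta+\lambda^2}-C .
\]
Thus there is $\beta_0>0$ such that $Rc_{N_\lambda}>0$ over $\{\beta\leq\beta_0\}$ for all small $\lambda$.

\textbf{Step (3)}. Over the compact set $\{\beta\geq\beta_0\}$, the induced metric is the warped product $h_\lambda+\lambda^2W^2g_{\mathbb{S}^f}$, where
\[
W=w\sqrt\beta,\qquad h_\lambda=h+\lambda^2w^2\big(d\sqrt\beta\big)^2 .
\]
As $\lambda\to 0$, the metrics $h_\lambda$ converge smoothly to $h$. So the horizontal Ricci tensor converges uniformly to
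\[
Rc_{h,W}=Rc_{h,w}+f\Big(\frac{B}{2\beta}+\frac{d\beta^2}{4\beta^2}\Big)>0 .
\]
By (\ref{eq vertical}), the vertical Ricci curvature is $(f-1)\lambda^{-2}W^{-2}+O(1)$. Hence $Rc_{N_\lambda}>0$ on this region too, for small $\lambda$.
\end{proof}

\section{A conformal change near the fixed points}

On $(X^m,g)$, consider the linear operator
\[
\mathcal{L}u=\frac{\Delta u}{q}\,g-\nabla^2u .
\]

\begin{lemma}\label{lem conformal}
Assume $m\geq 2$ and (\ref{eq qf}), and put $\alpha=m-2+q$. Let $u>0$ be a smooth function on an open subset of $X$, and set $h=u^{-2/q}g$ and $w=u^{\alpha/(qf)}$. Then
\[
Rc_{h,w}\geq Rc_g+\frac{\mathcal{L}u}{u}.
\]
\end{lemma}

\begin{proof}
Put $\psi=-\frac1q\log u$, so that $h=e^{2\psi}g$ and $w=e^{-\alpha\psi/f}$. Derivatives and norms without a subscript refer to $g$. We have
\begin{align*}
Rc_h&=Rc_g-(m-2)\big(\nabla^2\psi-d\psi^2\big)-\big(\Delta\psi+(m-2)|d\psi|^2\big)g,\\
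-f\,\frac{\nabla_h^2w}{w}&=\alpha\big(\nabla^2\psi-2\,d\psi^2+|d\psi|^2g\big)-\frac{\alpha^2}{f}\,d\psi^2 .
\end{align*}
Adding these,
\[
Rc_{h,w}=Rc_g+q\nabla^2\psi-\big(\Delta\psi-q|d\psi|^2\big)g+\Big(m-2-2\alpha-\frac{\alpha^2}{f}\Big)d\psi^2 .
\]
Since $q\nabla^2\psi=-u^{-1}\nabla^2u+q^2d\psi^2$ and $\Delta\psi-q|d\psi|^2=-(qu)^{-1}\Delta u$, this becomes
\[
Rc_{h,w}=Rc_g+\frac{\mathcal{L}u}{u}+\Big(q^2-(m-2)-2q-\frac{\alpha^2}{f}\Big)d\psi^2 .
\]
The last coefficient is nonnegative by (\ref{eq qf}).
\end{proof}

Let $S\subset X$ be the union of the fixed point sets of all $\gamma\neq e$.

\begin{lemma}\label{lem potential}
Under the assumptions of Theorem \ref{thm remove}, suppose $S\neq\emptyset$. Then there are a $G$-invariant smooth function $v$ on $X\setminus S$ and constants $A,C>0$ such that $v\to-\infty$ at $S$ and
\[
\mathcal{L}v\geq-Cg\ \text{ on }X\setminus S,\qquad\mathcal{L}v>0\ \text{ on }\{v\leq-A\}.
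\]
\end{lemma}

\begin{proof}
For each $\gamma\neq e$ having fixed points, let $\rho_\gamma$ be the distance to its fixed point set. This set is a finite disjoint union of compact submanifolds. Choose $\rho_0>0$ such that every $\rho_\gamma$ is smooth on $\{0<\rho_\gamma<2\rho_0\}$. Let $\xi$ be a smooth function on $(0,\infty)$ which equals $\log\rho$ near $0$ and is constant for $\rho\geq\rho_0$. Put
\[
v=\sum_\gamma\xi(\rho_\gamma).
\]
The group $G$ permutes the summands, so $v$ is invariant. Each summand is bounded above, so $v\to-\infty$ at $S$.

Near a component of codimension $\ell\geq q+3$, the function $\rho=\rho_\gamma$ satisfies
\[
\nabla^2\log\rho=\rho^{-2}\big(\Pi-2\,d\rho^2\big)+O(\rho^{-1}),
\]
where $\Pi$ is the quadratic form of an orthogonal projection of rank $\ell$. Therefore
\[
\mathcal{L}\log\rho\geq\Big[\Big(\frac{\ell-2}{q}-1\Big)\rho^{-2}-O(\rho^{-1})\Big]g\geq\Big[\frac{1}{q\rho^2}-O(\rho^{-1})\Big]g .
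\]
So each $\mathcal{L}\xi(\rho_\gamma)$ is bounded below, and its least eigenvalue tends to $+\infty$ as $\rho_\gamma\to 0$. Finally, $\min_\gamma\rho_\gamma$ tends to $0$ uniformly on $\{v\leq-A\}$ as $A\to\infty$. The lemma follows from the linearity of $\mathcal{L}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm remove}]
If $S=\emptyset$, take $N=X\times\mathbb{S}^f$. Otherwise let $v$ be given by Lemma \ref{lem potential}, and choose $\kappa>0$ with $Rc_g\geq\kappa g$. The set $X\setminus S$ is connected, since $S$ is a finite union of compact submanifolds of codimension at least $2$. Fix $x_0\notin S$, and join it to all points of its orbit by paths in $X\setminus S$.

By Sard's theorem, we can choose $T>A+C/\kappa$ such that $0$ is a regular value of $u=v+T$, and $u>1$ on these paths. We claim that
\[
u\,Rc_g+\mathcal{L}u>0\qquad\text{on }\{u>0\}.
\]
Where $v\leq-A$, both terms are positive. Elsewhere $u>T-A$, so the sum is at least $\big((T-A)\kappa-C\big)g>0$. This proves the claim. By Lemma \ref{lem conformal}, the corresponding $h$ and $w$ satisfy $Rc_{h,w}>0$ on $\{u>0\}$.

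The set $\{u\geq 0\}$ is a compact subset of $X\setminus S$. On the level set $\{u=\delta\}$, for small $\delta>0$, the quantities $|\nabla u|^{-1}$ and $|\nabla^2u|$ are bounded independently of $\delta$. The second fundamental form of the boundary of $\{u\geq\delta\}$ with respect to $h$ is
\[
\delta^{-\frac1q}\Big(-\frac{\nabla^2u}{|\nabla u|}+\frac{|\nabla u|}{q\delta}\,g\Big).
\]
It is positive definite for small $\delta$. Fix such a $\delta<1$, and let $\Omega$ be the component of $\{u\geq\delta\}$ containing $x_0$. It contains the orbit of $x_0$, so it is $G$-invariant. It is disjoint from $S$, so it has nonempty boundary and $G$ acts freely on it. Now apply Proposition \ref{prop close}.
\end{proof}

\section*{Part III. Generators of fundamental groups}

\section{The linear upper bound}

We need two theorems from group theory.

\begin{theorem}[Guralnick \cite{Guralnick}, Lucchini \cite{Lucchini}]\label{thm GL}
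If every Sylow subgroup of a finite group $Q$ can be generated by $d$ elements, then $\gen(Q)\leq d+1$.
\end{theorem}

\begin{theorem}[Linnell--Warhurst \cite{LW}; see {\cite[Theorem 1]{KN}}]\label{thm LW}
If $\Gamma$ is virtually polycyclic and every finite quotient of $\Gamma$ can be generated by $d$ elements, then $\gen(\Gamma)\leq d+1$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm upper}]
\textbf{Step (1)}. We first bound the Betti numbers. Let $k\leq b_1(M;\Fp)$ be a positive integer. Then $\pi_1(M)$ surjects onto $G=(\mathbb{Z}/p)^k$. So $G$ acts freely and isometrically on a connected cover $N$ of $M$, which is compact if $M$ is.

We have $\Fp[G]\cong\Fp[T_1,\dots,T_k]/(T_1^p,\dots,T_k^p)$, and $I$ is generated by $T_1,\dots,T_k$. Hence $H_G(t)=(1+t+\dots+t^{p-1})^k$, and for $0<t<1$,
\begin{equation}\label{eq ratio}
\frac{H_G(t)}{H_G(t^L)}=\Big(\frac{1+t+\dots+t^{L-1}}{1+t^p+\dots+t^{(L-1)p}}\Big)^k\geq\Big(\frac{1+t}{1+t^L}\Big)^k .
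\end{equation}
The inequality holds because the middle term is smallest for $p=2$.

Take $L=5$ and $t=\frac35$, for which $\frac{1+t}{1+t^5}>1.48$. By (\ref{eq complete}),
\[
1.48^k<10.5^n<1.48^{6n},
\]
so $k\leq 6n-1$.

If $M$ is compact, take $L=2$ and $t=\sqrt2-1$. Then (\ref{eq compact}) gives $\big(\frac{1+\sqrt2}{2}\big)^k\leq 2^n$, that is, $k\leq c_0n$.

For (3), suppose that $k=n+1$ is possible. Put $\delta=\frac{1}{4n+4}$ and $t=1-2\delta$. The assumption on $p$ gives $t^p\leq e^{-2\delta p}\leq\delta$. The equality in (\ref{eq ratio}) and Bernoulli's inequality yield
\[
\frac{H_G(t)}{H_G(t^2)}\geq\Big(\frac{2-2\delta}{1+\delta}\Big)^{n+1}\geq 2^{n+1}(1-2\delta)^{n+1}>2^n .
\]
This contradicts (\ref{eq compact}).

\textbf{Step (2)}. Let $\Gamma\subseteq\pi_1(M)$ be finitely generated. By \cite{Milnor} and \cite{Gromov-poly} it is virtually nilpotent, and hence virtually polycyclic. Let $Q$ be a finite quotient of $\Gamma$, let $P$ be a Sylow $p$-subgroup of $Q$, and let $\Gamma'\subseteq\Gamma$ be the preimage of $P$. The cover $M'$ of $M$ with $\pi_1(M')=\Gamma'$ is complete with $Rc\geq 0$.

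By Burnside's basis theorem, $P$ surjects onto $(\mathbb{Z}/p)^{\gen(P)}$. So Step (1) gives
\[
\gen(P)\leq b_1(M';\Fp)\leq 6n-1 .
\]
Theorem \ref{thm GL} gives $\gen(Q)\leq 6n$, and Theorem \ref{thm LW} gives $\gen(\Gamma)\leq 6n+1$.

If $M$ is compact and $\Gamma=\pi_1(M)$, then $M'$ is compact. In this case $\gen(P)\leq c_0n$, and the same argument gives $\gen(\Gamma)\leq c_0n+2$.
\end{proof}

\section{Positive Ricci curvature with many reflections}

The next lemma is a version of the surgery of Sha and Yang \cite{SY}. We give a proof, based on the Riemannian Schwarzschild--de Sitter metric, because we need its precise form.

Let $(s,\theta)$ be polar coordinates on $D^2$. The Ricci tensor of the metric $ds^2+a(s)^2d\theta^2+b(s)^2g_{\mathbb{S}^2}$ on $D^2\times\mathbb{S}^2$ is diagonal, with eigenvalues
\begin{gather*}
R_s=-\frac{a''}{a}-2\frac{b''}{b},\qquad R_\theta=-\frac{a''}{a}-2\frac{a'b'}{ab},\\
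R_{\mathbb{S}}=-\frac{b''}{b}-\frac{a'b'}{ab}+\frac{1-(b')^2}{b^2}.
\end{gather*}

\begin{lemma}\label{lem hole}
For every $r_0\in(0,1)$ there are $r_2\in(0,r_0)$ and a smooth metric of this form, defined for $0\leq s\leq s_2$, with the following properties.
\begin{enumerate}
\item Near $s_2$, the function $a$ is constant and $b(s)=\sin(r_2+s-s_2)$.
\item $R_s>0$, $R_{\mathbb{S}}>0$ and $R_\theta\geq 0$ everywhere, and $R_\theta>0$ wherever $a'\neq 0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $r=r_0/2$, $b_1=\sin r$, $\mu=b_1^3/3$ and
\[
\Psi(b)=1-\frac{2\mu}{b}-\frac{b^2}{3}.
\]
On $(0,b_1)$ we have $\Psi'>0$, and $\Psi$ increases from $-\infty$ to $\cos^2r$. Let $b_0$ be its zero in this interval. Solve $b''=\frac12\Psi'(b)$ with $b(0)=b_0$ and $b'(0)=0$. Then $(b')^2=\Psi(b)$, and $b$ reaches $b_1$ at a first time $s_1>0$.

On $[0,s_1]$ put $a=b'/b''(0)$. The function $b$ is even, $a$ is odd, and $a'(0)=1$, so the metric is smooth at $s=0$. We have
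\[
\frac{a''}{a}=-\frac{2\mu}{b^3}-\frac13,\qquad\frac{a'b'}{ab}=\frac{b''}{b}=\frac{\mu}{b^3}-\frac13,
\]
which gives $R_s=R_\theta=R_{\mathbb{S}}=1$. Also $a'>0$ on $[0,s_1)$, $a'(s_1)=0$ and $b'(s_1)=\cos r$.

On $[s_1,s_2]$, where $s_2=s_1+r/2$, put $a=a(s_1)$ and $b=\sin(r+s-s_1)$. There $R_s=R_{\mathbb{S}}=2$ and $R_\theta=0$. The functions $a,b$ are now $C^1$ and piecewise smooth, and (1) holds with $r_2=3r/2$.

It remains to smooth them at $s_1$. Fix $K>2\sup|b'/b|$. Since $a''(s_1-)=-a(s_1)<0$, we have
\begin{equation}\label{eq smoothing}
a'\geq 0,\qquad -a''\geq Ka'
\end{equation}
almost everywhere in a neighborhood of $s_1$. Convolve $a$ and $b$ with the same nonnegative mollifier of small width. Patch the results to $a$ and $b$ by a fixed cut-off function, which is supported in this neighborhood and equals $1$ near $s_1$.

The expressions $R_s$ and $R_{\mathbb{S}}$ are affine in the bounded functions $a'',b''$, with coefficients depending continuously on $a,b,a',b'$. So they stay at least $1-o(1)$ as the width tends to $0$. Convolution preserves (\ref{eq smoothing}). So where the cut-off function equals $1$, we get $R_\theta\geq(K-2b'/b)\,a'/a$, as required in (2). In the left patching region the convergence is smooth and $R_\theta\to 1$. In the right patching region $a$ remains constant.
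\end{proof}

\begin{prop}\label{prop reflections}
For every $j\geq 1$ there is a compact manifold $X^{j+3}$ with $Rc>0$ and an isometric action of $O(2)^j$ with the following property. If $\gamma\in O(2)^j$ has $\ell$ nontrivial coordinates, then every component of its fixed point set has codimension at least $\ell$.
\end{prop}

\begin{proof}
\textbf{Step (1)}. Choose disjoint balls $B_{r_0}(x_1),\dots,B_{r_0}(x_j)$ in the unit sphere $\mathbb{S}^3$, and apply Lemma \ref{lem hole}. Consider $\mathbb{S}^3\times T^j$, where each circle has length $2\pi a(s_2)$. For each $i$, replace $B_{r_2}(x_i)\times T^j$ by $D^2\times\mathbb{S}^2\times T^{j-1}$, in such a way that the $i$-th circle bounds $D^2$. This gives a smooth compact Riemannian manifold $(X,g_0)$ with an isometric action of $O(2)^j$.

Each piece of $X$ is a product of a manifold with trivial action and $j$ circles or discs, and the $i$-th copy of $O(2)$ acts on the $i$-th of these in the standard way. This proves the statement about fixed points.

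Let $C_i=\{0\}\times\mathbb{S}^2\times T^{j-1}$ be the core of the $i$-th new piece. On the dense open set $X^\circ=X\setminus\bigcup_iC_i$ we can write
\[
g_0=h+\sum_{i=1}^ja_i^2\,d\theta_i^2,
\]
where $h$ is a metric on a $3$-dimensional base. Here $a_i=a(s)$ on the $i$-th new piece, and $a_i$ is constant elsewhere.

For any metric of this form, the Ricci tensor is block diagonal with respect to the base and the $j$ circles. Its value on the unit vector of the $i$-th circle is $-\Delta\log a_i$, where $\Delta$ is the Laplacian of the total metric. For $g_0$, denote this value by $R_i$. It equals $R_\theta$ on the $i$-th new piece and $0$ elsewhere, so it extends continuously to $X$. Put
\[
Z_i=\{x\in X\setminus C_i:\ da_i(x)=0\}.
\]
This set is compact, since $a'(0)=1$. By Lemma \ref{lem hole}, $R_i\geq 0$ on $X$, $R_i>0$ on $X\setminus Z_i$, and the base block has a positive lower bound.

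\textbf{Step (2)}. We spread the positivity of $R_i$ by a perturbation, in the spirit of \cite{Ehrlich}. Choose an $O(2)^j$-invariant smooth function $\chi_i$ with mean value $1$, supported in $X\setminus Z_i$. Solve $\Delta u_i=\chi_i-1$ and average the solution over $O(2)^j$. Then multiply it by an invariant cut-off function which is $0$ near $C_i$ and $1$ near $Z_i$. We get an invariant smooth function $u_i$ which vanishes near $C_i$ and satisfies $\Delta u_i=-1$ on $Z_i$.

The invariant metrics
\[
g_\epsilon=h+\sum_{i=1}^je^{2\epsilon u_i}a_i^2\,d\theta_i^2
\]
are smooth on $X$, and converge smoothly to $g_0$ as $\epsilon\to 0$. So the base block keeps a positive lower bound for small $\epsilon$. With $U=\sum_lu_l$, the Ricci curvature of $g_\epsilon$ along the $i$-th circle is
\[
R_i-\epsilon\big(\Delta u_i+\langle\nabla U,\nabla\log a_i\rangle\big)-\epsilon^2\langle\nabla U,\nabla u_i\rangle .
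\]
The term in parentheses equals $-1$ on $Z_i$. Hence the whole expression is at least $\epsilon/2$ on a fixed open neighborhood of $Z_i$, for small $\epsilon>0$. Outside this neighborhood $R_i$ has a positive lower bound, and the Ricci tensor changes only by $O(\epsilon)$.

So for small $\epsilon>0$ we have $Rc_{g_\epsilon}\geq\frac{\epsilon}{2}g_\epsilon$ on $X^\circ$, and by continuity on $X$.
\end{proof}

\section{Fundamental groups with almost $2n$ generators}

\begin{proof}[Proof of Theorem \ref{thm lower}]
For $n\geq 10^5$, put
\[
q=f=\lceil 2n^{\frac23}\rceil,\qquad m=n-q,\qquad j=m-3 .
\]
Then (\ref{eq qf}) holds, because
\[
m+2q+\frac{(m+q)^2}{f}=n+q+\frac{n^2}{q}\leq 2n+\frac{q^2}{8}\leq q^2 .
\]
Let $X^m$ be given by Proposition \ref{prop reflections}. The diagonal matrices form a subgroup $E\cong\mathbb{F}_2^{2j}$ of $O(2)^j$. Let $\mathcal{B}\subset E$ be the set of nontrivial elements with at most $q+2$ nontrivial coordinates. Then
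\[
|\mathcal{B}|\leq(3j+1)^{q+2}\leq(3n)^{q+2}.
\]

We choose a subgroup avoiding $\mathcal{B}$ by the Gilbert--Varshamov argument. A random linear functional on $E$ vanishes on a given nonzero vector with probability $\frac12$. So for any set of nonzero vectors, the kernel of some functional contains at most half of them. Repeating this at most $\log_2|\mathcal{B}|+1$ times and intersecting the kernels, we obtain a subgroup $G\cong(\mathbb{Z}/2)^k$ of $E$ with $G\cap\mathcal{B}=\emptyset$ and
\[
k\geq 2j-(q+2)\log_2(3n)-1\geq 2n-(q+4)\log_2(12n).
\]
For $n\geq 10^5$ we have $q+4\leq 2.01\,n^{2/3}$, $\log_2(12n)\leq 1.8\log n$ and $4\log n<n^{1/3}$. Hence
\[
k\geq 2n-4n^{\frac23}\log n>n .
\]

Every nontrivial element of $G$ has at least $q+3$ nontrivial coordinates, so its fixed point set in $X$ has codimension at least $q+3$. By Theorem \ref{thm remove}, $G$ acts freely and isometrically on a compact connected manifold $N$ of dimension $m+f=n$ with $Rc>0$. Then $M=N/G$ has $Rc>0$, and $\pi_1(M)$ surjects onto $G$. Therefore
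\[
\gen\big(\pi_1(M)\big)\geq b_1(M;\mathbb{F}_2)\geq k . \qedhere
\]
\end{proof}

\end{document}
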